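\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Rem}[subsection]{Remark}
\newtheorem{Def}[subsection]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\av}[1]{\langle #1\rangle}
\newenvironment{proofof}[1]{\medskip{\sc Proof of #1}}{\quad$\square$\medskip}

\title[The Picard Principle and Dimension Four]
{The Picard Principle for Schr\"{o}dinger's Equation and the Critical Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\subset\R^n$ be a bounded $C^2$ domain, let $z\in\overline\Omega$, and let $\omega$ be a nonnegative measure. The Picard principle asserts that the positive solutions of $-\triangle u=\omega u$ in $\Omega\setminus\{z\}$ which vanish on $\partial\Omega\setminus\{z\}$ are all proportional. For an interior point $z$, we prove that it holds for every $\omega$ if $n\le4$, and that it fails for some smooth potentials if $n\ge5$. This settles a problem left open by the work of Hansen and Netuka. The threshold is the same for the positive Liouville theorem on $\R^n$, and it is $n=2$ for a boundary point.

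The positive results come from a Harnack inequality for quotients of solutions, whose constant does not depend on the potential. It is proved for Green's kernel modified so as to be quasi-metric. In higher dimensions, uniqueness holds if the form bound of $\omega$ stays below $1$ on a sequence of shells.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a bounded $C^2$ domain $\Omega\subset\R^n$, $n\ge2$, and a point $z\in\overline\Omega$. Let $\omega\ge0$ be a locally finite Borel measure on $\Omega_z=\Omega\setminus\{z\}$, for example $d\omega=q\,dx$ with $q\ge0$ smooth away from $z$. We study uniqueness for the problem
\begin{equation}\label{pole}
\left\{\begin{aligned}
-\triangle u&=\omega u,\quad u>0 &&\mbox{in }\Omega\setminus\{z\},\\
u&=0 &&\mbox{on }\partial\Omega\setminus\{z\},
\end{aligned}\right.
\end{equation}
and for its counterpart with $\omega$ locally finite on the whole space,
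\begin{equation}\label{entire}
-\triangle u=\omega u,\quad u>0\quad\mbox{in }\R^n,\qquad n\ge3 .
\end{equation}
Nothing is prescribed at $z$ or at infinity. The \emph{Picard principle} is said to hold if any two solutions are proportional. For \eqref{entire} this property is also called the positive Liouville theorem.

Our results decide in which dimensions the principle holds for every $\omega$.

Let $G(x,y)$ and $P(x,z)$ be the Green's function and the Poisson kernel of $\Omega$, and let $\delta(x)=\mathrm{dist}(x,\partial\Omega)$. Set
\[
m(x)=\begin{cases}G(x,z),&z\in\Omega,\\ P(x,z),&z\in\partial\Omega,\end{cases}
\qquad Tu(x)=\int G(x,y)\,u(y)\,d\omega(y).
\]
We include \eqref{entire} by taking $\Omega_z=\R^n$, $z=\infty$, $m=1$ and $G(x,y)=c_n|x-y|^{2-n}$. Both problems then take the form
\begin{equation}\label{inteq}
u=Tu+am,\qquad a\ge0 \mbox{ a constant}.
\end{equation}
We require $u\in L^2(\omega)$ away from the pole (Definition \ref{defsol}). This is automatic for continuous solutions when $\omega$ is finite away from the pole. We write $\|T\|$ for the norm of $T$ on $L^2(\omega)$.

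For $\omega=0$ the principle is classical. For potentials of the opposite sign, that is, for $\triangle u=qu$ with $q\ge0$, it can fail even in the plane (see \cite{NT} and the references there). Pinchover \cite{P1} proved it for Fuchsian potentials, $|q(x)|\le C|x-z|^{-2}$. For radial potentials of our sign see \cite{I}. The closest earlier work is that of Hansen and Netuka \cite{HN}, who treat the punctured ball with $\omega$ a local Kato measure on $\R^n\setminus\{0\}$. They show that a solution exists exactly when $\|T\|\le1$. They also prove the Picard principle provided that $\omega$ is small, or not far from radial, on a suitable sequence of shells. Whether it holds for all $\omega$ is left undecided there, and we know of no later proof or counterexample for $n\ge3$.

\begin{Thm}\label{mainthm}
(i) Suppose $z\in\Omega$ and $n\le4$, or $z\in\partial\Omega$ and $n=2$. Then the Picard principle holds for \eqref{pole}, for every $\omega$.

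(ii) Conversely, let $\Omega$ be the unit ball, and suppose $z=0$ and $n\ge5$, or $z\in\partial\Omega$ and $n\ge3$. Then there exists $q\in C^\infty(\R^n\setminus\{z\})$, $q\ge0$, such that \eqref{pole} with $d\omega=q\,dx$ has infinitely many linearly independent solutions in $C^\infty(\overline\Omega\setminus\{z\})$.
\end{Thm}

Thus, in the setting of \cite{HN} with $n\le4$, the solutions form exactly one ray if $\|T\|\le1$, and there are none otherwise. An interior pole in the plane is included for completeness, and we do not claim that case as new.

\begin{Thm}\label{liouville}
(i) If $n=3$ or $n=4$, then the Picard principle holds for \eqref{entire}, for every $\omega$.

(ii) Conversely, if $n\ge5$, there exists $q\in C^\infty(\R^n)$, $q\ge0$, such that \eqref{entire} with $d\omega=q\,dx$ has infinitely many linearly independent smooth solutions. If $n\ge6$, we can arrange that
\begin{equation}\label{decay}
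q(x)\le C\,|x|^{-2}(\log|x|)^{16}\quad\mbox{for }|x|\ge2 .
\end{equation}
\end{Thm}

By \eqref{decay}, for $n\ge6$ the Fuchsian condition cannot be relaxed by an arbitrary power of the logarithm, even for nonnegative $q$.

The local fact behind the positive statements is the following. No Harnack inequality of this kind holds for $u$ itself, since every smooth positive superharmonic function solves an equation $-\triangle u=qu$ with $q\ge0$.

\begin{Thm}\label{harnack}
Let $2\le n\le4$. There is an absolute constant $C$ with the following property. If $\omega$ is a locally finite measure on $B(0,3)\subset\R^n$, and $u,v$ are positive continuous distributional solutions of $-\triangle u=\omega u$ in $B(0,3)$, then
\begin{equation}\label{quot}
\sup_{B(0,1)}\frac uv\le C\inf_{B(0,1)}\frac uv .
\end{equation}
For $n\ge5$ there is no such constant, even for smooth potentials.
\end{Thm}

In higher dimensions the principle is restored by the form bound
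\begin{equation}\label{form}
\int h^2\,d\omega\le\beta^2\int|\nabla h|^2\,dx
\end{equation}
with $\beta<1$. It is only needed for test functions supported in certain shells.

\begin{Thm}\label{subcrit}
Let $n\ge3$ and $z\in\overline\Omega$.

(i) Suppose there exist $\beta\in(0,1)$, $b>1$ and $r_j\to0$ such that \eqref{form} holds for all $j$ and all $h\in C_0^\infty(\{x\in\Omega:r_j<|x-z|<br_j\})$. Then the Picard principle holds for \eqref{pole}. The same is true for \eqref{entire}, with shells $\{r_j<|x|<br_j\}$ and $r_j\to\infty$.

(ii) Suppose $\|T\|<1$ and $u$ is a solution of \eqref{pole}. Let
\[
\Phi_r(x)=\int_{|y-z|>r}G(x,y)\,\frac{m(y)}{m(x)}\,d\omega(y).
\]
For each small $r>0$ there is a number $\gamma(r)>0$ such that
\begin{equation}\label{expest}
c\,e^{c\,\Phi_r(x)}\le\frac{u(x)}{\gamma(r)\,m(x)}\le C\,e^{C\,\Phi_r(x)}\quad\mbox{for }|x-z|\ge2r,
\end{equation}
where $c,C>0$ depend only on $\Omega$, $z$ and $\|T\|$. Moreover, $a>0$ in \eqref{inteq} if and only if $\int\delta m\,d\omega<\infty$, and in that case $u=a\sum_{j\ge0}T^jm$.
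\end{Thm}

If a solution exists, then \eqref{form} holds with $\beta=1$. So the principle can fail only when the best constant on the shells tends to $1$. Part (i) covers Fuchsian potentials $q\ge0$ (take $b$ close to $1$), and $q\in L^{n/2}$ (by Sobolev's inequality). For $z\in\partial\Omega$, the integral $\int\delta m\,d\omega$ in (ii) is the balayage of $\delta\,d\omega$ at $z$.

Our starting point is an idea of Frazier and Verbitsky \cite{FV1} (see also \cite{FV2}). They showed that $G(x,y)/(m(x)m(y))$ is a quasi-metric kernel when $m=P(\cdot,z)$, and then applied \cite{FNV} to estimate the minimal solution of $u=Tu+m$. We use the same modification to compare \emph{all} solutions of \eqref{inteq}, including those with $a=0$ and in the critical case $\|T\|=1$. The modification sends the pole to infinity, and the new kernel has a singularity of order $\sigma=n-2$ for an interior pole and $\sigma=n$ for a boundary pole. Localizing a quadratic form by a Lipschitz cutoff gains two powers of $|x-y|$, so it leaves a bounded error kernel exactly when $\sigma\le2$.

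Section \ref{poles} defines solutions and carries out the modification. The Harnack inequality and all the uniqueness statements are proved in Section \ref{unique}. The counterexamples are constructed in Section \ref{examples}.

\section{Solutions with a Pole}\label{poles}

We use standard facts about superharmonic functions from \cite{AG}. The notation $\approx$ means that the ratio of the two sides lies between positive constants depending only on $\Omega$ and $z$. A set is \emph{away from the pole} if it has positive distance from $z$, or is bounded when $z=\infty$.

\begin{Def}\label{defsol}
A solution of \eqref{pole} or \eqref{entire} is a Borel function $u:\Omega_z\to(0,\infty]$, $u\not\equiv\infty$, such that \eqref{inteq} holds at every point of $\Omega_z$ for some $a\ge0$, and $\int_Eu^2\,d\omega<\infty$ for every Borel set $E$ away from the pole.
\end{Def}

Solutions are superharmonic, and are finite a.e.\ with respect to both $dx$ and $\omega$. The integrability condition excludes additional poles. For instance, if $0<\gamma<n-2$ and $d\omega=\gamma(n-2-\gamma)|x|^{-2}dx$ on $\R^n$, then both $|x|^{-\gamma}$ and $|x|^{-(n-2-\gamma)}$ satisfy $u=Tu$. When they are distinct, only the less singular one lies in $L^2_{loc}(\omega)$.

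\begin{Lemma}\label{basic}
(i) Suppose $\omega$ is finite on sets away from the pole. Let $u$ be continuous on $\overline\Omega\setminus\{z\}$ (on $\R^n$, if $z=\infty$) and satisfy \eqref{pole} or \eqref{entire} in the sense of distributions. Then $u$ is a solution in the sense of Definition \ref{defsol}.

(ii) If $u$ is a solution, then $\|T\|\le1$ and $a=\inf u/m$.

(iii) Suppose that for any two solutions $u,v$ there is a constant $C$ with $u\le Cv$ on $\Omega_z$. Then the Picard principle holds.
\end{Lemma}

\begin{proof}
(i) If $z\in\Omega$, then $u$ extends to a superharmonic function on $\Omega$, whose Riesz measure is $u\,d\omega$ plus a mass $a\ge0$ at $z$. Its greatest harmonic minorant vanishes on $\partial\Omega$ and is therefore $0$. If $z\in\partial\Omega$, that minorant is nonnegative and vanishes on $\partial\Omega\setminus\{z\}$, so it equals $aP(\cdot,z)$. If $z=\infty$, it is constant. In each case the Riesz decomposition gives \eqref{inteq}. The integrability condition is clear.

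(ii) Since $Tu\le u$ and $0<u<\infty$ $\omega$-a.e., Schur's test gives $\|T\|\le1$. It remains to see that $Tu\ge\epsilon m$ is impossible for $\epsilon>0$. If $z\in\partial\Omega$ or $z=\infty$, this is because a potential has no positive harmonic minorant. If $z\in\Omega$, the ratio of the means of $Tu$ and $m$ over $\partial B(z,r)$ tends, as $r\to0$, to the mass of $u\,d\omega$ at $z$, which is $0$.

(iii) Let $u,v$ be solutions with constants $a_u,a_v$. By hypothesis they are finite on the same set. Let $\gamma$ be the infimum of $u/v$ over that set. Then $u\ge\gamma v$, so $a_u\ge\gamma a_v$ by (ii). The function
\[
w=T(u-\gamma v)+(a_u-\gamma a_v)m
\]
satisfies $w+\gamma v=u$ everywhere. If $w\not\equiv0$, then $w$ is a solution, so $v\le Cw$ and $u\ge(\gamma+1/C)v$. This contradicts the choice of $\gamma$. Hence $u=\gamma v$.
\end{proof}

A symmetric measurable kernel $K:X\times X\to(0,\infty]$ is \emph{quasi-metric} if $d=1/K$ satisfies $d(x,y)\le\kappa(d(x,w)+d(w,y))$ for some $\kappa\ge1$ and all $x,y,w\in X$. For $x,y\in\Omega$ let
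\[
\rho(x,y)=\begin{cases}|x-y|^{n-2}\big(|x-y|^2+\delta(x)^2+\delta(y)^2\big),&n\ge3,\\[1mm]
\delta(x)\delta(y)\big/\log\big(1+\delta(x)\delta(y)|x-y|^{-2}\big),&n=2,\end{cases}
\]
and extend $\rho$ to $\overline\Omega\times\overline\Omega$ by continuity. We recall from \cite{FV1}, Sections 2 and 3, that $\rho$ is a quasi-metric on $\overline\Omega$, that $\int_\Omega G(x,y)\,dy\approx\delta(x)$, and that
\begin{equation}\label{green}
G(x,y)\approx\frac{\delta(x)\delta(y)}{\rho(x,y)},\qquad m(x)\approx\frac{\delta(x)}{\rho(x,z)} .
\end{equation}

The next lemma is from \cite{HN}, Section 8, and in normed spaces from \cite{P2}. We quote it as stated in \cite{FV1}.

\begin{Lemma}\label{inversion}
If $\rho$ is a quasi-metric with constant $\kappa$, then $\rho(x,y)/(\rho(x,z)\rho(y,z))$ is a quasi-metric on the complement of $z$, with constant $4\kappa^2$.
\end{Lemma}

On $X=\Omega_z$ define
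\[
K(x,y)=\frac{G(x,y)}{m(x)m(y)},\qquad d\tilde\omega=m^2\,d\omega,\qquad\tilde u=\frac um .
\]
By \eqref{green},
\begin{equation}\label{dmod}
d(x,y)=\frac1{K(x,y)}\approx\frac{\rho(x,y)}{\rho(x,z)\rho(y,z)}\le\frac C{\rho(x,z)}+\frac C{\rho(y,z)},
\end{equation}
and $K$ is quasi-metric by Lemma \ref{inversion}. For $z=\infty$ the kernel $K=G$ is already quasi-metric. Equation \eqref{inteq} becomes
\begin{equation}\label{modeq}
\tilde u(x)=\int_XK(x,y)\tilde u(y)\,d\tilde\omega(y)+a .
\end{equation}
The map $u\mapsto\tilde u$ is unitary from $L^2(\omega)$ onto $L^2(\tilde\omega)$, so the operator in \eqref{modeq} has norm $\|T\|$.

Let $\sigma=n$ if $z\in\partial\Omega$, and $\sigma=n-2$ otherwise. Suppose $z\ne\infty$. If $\sigma>0$, the formulas for $\rho$ show that, for some $r_0>0$ and all $x,y\in\Omega$,
\begin{equation}\label{rho}
\rho(x,z)\approx|x-z|^\sigma,\qquad\rho(x,y)\ge c|x-y|^\sigma\ \mbox{ if }|x-z|\le r_0 .
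\end{equation}
If $\sigma=0$, the same estimates hold with $t^\sigma$ replaced by $1/\log(D/t)$, where $D=3\,\mathrm{diam}\,\Omega$.

\begin{Def}\label{defcut}
A cutoff of order $s\ge2$ with constant $A\ge1$ consists of a measurable set $B\subset X$, a number $R>0$ and a measurable function $\psi:X\to[0,1]$ vanishing off $B$, such that
\[
d(x,y)\le R\quad(x,y\in B),\qquad|\psi(x)-\psi(y)|^s\le A\,\frac{d(x,y)}R\quad(x,y\in X).
\]
Its shell is the set $S=\{0<\psi<1\}$.
\end{Def}

\begin{Lemma}\label{cutoffs}
There is a family of cutoffs of order $s=\max(2,\sigma)$, with a common constant $A$, whose sets $B$ are away from the pole and whose sets $\{\psi=1\}$ increase to $X$. If $\sigma>0$ and $b>1$ is fixed, we can take $S=\{r<|x-z|<br\}\cap\Omega$ and $R=Cr^{-\sigma}$ for all $r<r_0/b$. For $z=\infty$ we can take $S=\{r<|x|<br\}$ and $R=Cr^\sigma$ for all $r>0$.
\end{Lemma}

\begin{proof}
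For $z=\infty$, take $B=B(0,br)$ and $\psi=\min\big(1,\frac{(br-|x|)_+}{(b-1)r}\big)$. Then $|\psi(x)-\psi(y)|^\sigma\le Cr^{-\sigma}d(x,y)$. This suffices, since $s\ge\sigma$ and $|\psi(x)-\psi(y)|\le1$.

For $z\ne\infty$ and $\sigma>0$, take
\[
B=\{x\in\Omega:|x-z|>r\},\qquad\psi(x)=\min\Big(1,\frac b{b-1}\Big(1-\frac r{|x-z|}\Big)_+\Big).
\]
By \eqref{dmod} and \eqref{rho}, $d\le Cr^{-\sigma}$ on $B\times B$. If $\psi(x)\ne\psi(y)$, then one of the two points is within $br$ of $z$. Hence
\[
d(x,y)\ge c\Big(\frac{|x-y|}{|x-z||y-z|}\Big)^\sigma\ge c\Big|\frac1{|x-z|}-\frac1{|y-z|}\Big|^\sigma\ge c\,r^{-\sigma}|\psi(x)-\psi(y)|^\sigma .
\]

For $\sigma=0$, let $\ell(x)=\log(D/|x-z|)\ge1$. For large $L$ take $B=\{\ell<2L\}$ and $\psi=\min(1,(2-\ell/L)_+)$. By \eqref{dmod}, $d\le CL$ on $B\times B$. Suppose $\psi(x)\ne\psi(y)$ and $\ell(x)\ge\ell(y)$. Then $\ell(x)>L$. With $\xi=|x-y|/|y-z|$ we get
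\[
d(x,y)\ge cQ,\qquad Q=\frac{\ell(x)\ell(y)}{\ell(y)+\log(1/\xi)} .
\]
If $\xi\ge1/2$, then $Q\ge\ell(x)/2$. If $\xi<1/2$, then $Q\ge\xi$ and $\ell(x)-\ell(y)\le-\log(1-\xi)\le2\xi$. In both cases $\ell(x)-\ell(y)\le2Q$, so $|\psi(x)-\psi(y)|\le Cd(x,y)/L$.
\end{proof}

The quasi-metric property lets us restrict the equation to $B$.

\begin{Lemma}\label{tail}
Let $K$ be a quasi-metric kernel on $X$, and let $(B,R,\psi)$ be a cutoff of order $s$ with constant $A$. Let $\mu$ be a measure on $X\setminus B$, and let $f_0\ge0$ satisfy $\sup_Bf_0\le A\inf_Bf_0$. Then $f(x)=f_0(x)+\int K(x,y)\,d\mu(y)$ satisfies
\[
\psi(x)^sf(x)\le\kappa(A+1)\inf_Bf\quad\mbox{for all }x\in B .
\]
\end{Lemma}

\begin{proof}
Let $x,x'\in B$ and $y\notin B$. Since $\psi(y)=0$, we have $R\psi(x)^s\le A\,d(x,y)$. Therefore
\[
\psi(x)^sd(x',y)\le\kappa\,\psi(x)^s(R+d(x,y))\le\kappa(A+1)\,d(x,y),
\]
that is, $\psi(x)^sK(x,y)\le\kappa(A+1)K(x',y)$. Integrate in $y$ and add the inequality $f_0(x)\le Af_0(x')$.
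\end{proof}

\section{Uniqueness of Positive Solutions}\label{unique}

The main estimate is proved by De Giorgi's method of truncation. As in the nonlocal version of that method in \cite{CCV}, the negative part of the truncated function supplies a term of favorable sign. The symmetrization in Step 2 is the localization formula used in \cite{LY}. We need no Sobolev inequality, no doubling property of the measure, and no increase of the truncation level.

\begin{Lemma}\label{key}
Let $(B,\omega)$ be a $\sigma$-finite measure space. Let $K$ be a symmetric kernel on $B$ whose integral operator $T$ has norm at most $1$ on $L^2(\omega)$. Let $\psi:B\to[0,1]$ be measurable, $s\ge2$, $A\ge1$, $R>0$, and suppose
\begin{equation}\label{H1}
K(x,y)\ge1/R,\qquad|\psi(x)-\psi(y)|^s\le\frac A{R\,K(x,y)}\qquad(x,y\in B).
\end{equation}
If $s>2$, suppose also that for some $\lambda\in(0,1)$,
\begin{equation}\label{H2}
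\int w\,Tw\,d\omega\le\lambda\int w^2\,d\omega+\frac AR\Big(\int w\,d\omega\Big)^2
\end{equation}
for all $w\ge0$ vanishing off $S=\{0<\psi<1\}$.

Let $u,v,f,g\ge0$ satisfy $u=Tu+f$ and $v=Tv+g$ everywhere on $B$, with $u\in L^2(\omega)$ and $\psi^sf\le A\inf_Bf$. Suppose that
\[
\av u=\frac1R\int u\,d\omega+\inf_Bf,\qquad\av v=\frac1R\int v\,d\omega+\inf_Bg
\]
are positive and finite. Then
\begin{equation}\label{keyest}
\frac{u(x)}{\av u}\le k\,\frac{v(x)}{\av v}\quad\mbox{whenever }\psi(x)>\frac34,
\end{equation}
where $k$ depends only on $s$, $A$ and, if $s>2$, on $\lambda$.
\end{Lemma}

\begin{proof}
Replacing $K$ by $RK$ and $\omega$ by $\omega/R$, we may assume $R=1$. We may also assume $\av u=\av v=1$. If $s=2$, put $\lambda=1$. Then \eqref{H2} holds in all cases.

\emph{Step 1: truncation.} Let $k$ be a large constant, to be fixed in Step 2. Where $u<\infty$, set $W=(u-kv)_+$ and $W'=(kv-u)_+$; elsewhere set both equal to $0$. Then $u+W'=kv+W$ $\omega$-a.e. Apply $T$ and add $f+kg$ to obtain
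\[
u+TW'+kg=kv+TW+f\quad\mbox{everywhere on }B .
\]
Since $K\ge1$, we have $TW'+kg\ge\int(kv-u)\,d\omega+k\inf g\ge k-1$. Thus
\begin{equation}\label{trunc}
u+k-1\le kv+TW+f\quad\mbox{on }B .
\end{equation}
Note that $W\le u$, so $W\in L^2(\omega)$ and $\int W\,d\omega\le1$. Also $\psi^sf\le A$.

\emph{Step 2: $W$ vanishes in the middle of the shell.} Let $\phi=|2\psi-1|$ and $A_1=2^sA$, so that $K(x,y)|\phi(x)-\phi(y)|^s\le A_1$ when $\phi(x)\ne\phi(y)$. For $j\ge0$ let
\[
\tau_j=\tfrac12(1+2^{-j}),\quad\tau_j'=\tau_j-2^{-j-3},\quad E_j=\{\phi<\tau_j\},\quad E_j'=\{\phi<\tau_j'\}.
\]
Then $E_0=S$ and $\tau_j'-\tau_{j+1}=2^{-j-3}$. Put $E_{-1}=B$ and $Y_j=\int_{E_j}W\,d\omega$. We claim that, for a suitable $k$,
\begin{equation}\label{induct}
Y_j\le2^{-(s+1)j}\quad\mbox{for all }j\ge-1 .
\end{equation}
This is clear for $j=-1,0$. Assume it for all indices up to some $j\ge0$.

Let $x\in E_j'$. If $0\le i\le j$ and $y\notin E_i$, then $\phi(y)-\phi(x)\ge2^{-i-3}$. Splitting $B\setminus E_j$ into the sets $E_{i-1}\setminus E_i$, we get
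\[
\int_{B\setminus E_j}K(x,y)W(y)\,d\omega(y)\le A_1\sum_{i=0}^j2^{s(i+3)}Y_{i-1}\le2^{4s+2}A_1 .
\]
Moreover $\psi(x)>1/16$, so $f(x)\le16^sA$. Let $C_1=1+16^sA+2^{4s+2}A_1$, and take $k>C_1$. By \eqref{trunc},
\begin{equation}\label{local}
W+k-C_1\le T(\chi_{E_j}W)\quad\mbox{on }E_j'\cap\{W>0\}.
\end{equation}

Let $\zeta=\min(1,2^{j+3}(\tau_j'-\phi)_+)$ and $\eta=\zeta^{s/2}$. Then $\eta=1$ on $E_{j+1}$ and $\eta=0$ off $E_j'$. Multiply \eqref{local} by $\eta^2W$, integrate, and use the symmetry of $K$:
\begin{multline}\label{energy}
\int\eta^2W^2\,d\omega+(k-C_1)Y_{j+1}\\
\le\int_{E_j}\int_{E_j}K(x,y)\,\frac{\zeta(x)^s+\zeta(y)^s}2\,W(x)W(y)\,d\omega(x)\,d\omega(y).
\end{multline}
There is a constant $C_2=C_2(s,\lambda)$ such that
\begin{equation}\label{elem}
\frac{\xi_1^s+\xi_2^s}2\le(2-\lambda)(\xi_1\xi_2)^{s/2}+C_2|\xi_1-\xi_2|^s\qquad(\xi_1,\xi_2\ge0).
\end{equation}
For $s=2$ and $\lambda=1$ this is an identity with $C_2=1/2$. For $\lambda<1$, by homogeneity take $\xi_1=1\ge\xi_2$. The first term on the right suffices when $\xi_2$ is close to $1$, and the second suffices otherwise.

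Insert \eqref{elem} in \eqref{energy}. To the first resulting term apply \eqref{H2} with $w=\eta W$, noting that $(2-\lambda)\lambda\le1$. In the second, use $K(x,y)|\zeta(x)-\zeta(y)|^s\le2^{s(j+3)}A_1$. The right side of \eqref{energy} is then at most
\[
\int\eta^2W^2\,d\omega+C_3\,2^{sj}\,Y_j^2,\qquad C_3=2A+2^{3s}C_2A_1 .
\]
The integral is finite and cancels, leaving
\[
(k-C_1)Y_{j+1}\le C_3\,2^{sj}Y_j^2\le C_3\,2^{-(s+1)j}.
\]
With $k=C_1+2^{s+1}C_3$ this proves \eqref{induct} for $j+1$. Letting $j\to\infty$, we find that $W=0$ $\omega$-a.e.\ on $\{1/4\le\psi\le3/4\}$.

\emph{Step 3: the inner region.} Let $F=\{\psi>3/4\}$. If $x\in F$ and $\psi(y)<1/4$, then $K(x,y)\le2^sA$. Also $f\le2^sA$ on $F$. So \eqref{trunc} and Step 2 give
\begin{equation}\label{inner}
u+k-C_1\le kv+T(\chi_FW)\quad\mbox{everywhere on }F .
\end{equation}
Hence $W+k-C_1\le T(\chi_FW)$ on $F\cap\{W>0\}$. Multiplying by $\chi_FW$, integrating, and using $\|T\|\le1$, we obtain $(k-C_1)\int_FW\,d\omega\le0$. Therefore $T(\chi_FW)\equiv0$, and \eqref{inner} yields $u\le kv$ at every point of $F$.
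\end{proof}

\begin{proofof}{Theorems \ref{mainthm} (i) and \ref{liouville} (i).}
In all these cases $\sigma\le2$, so the cutoffs of Lemma \ref{cutoffs} have order $s=2$. Let $u,v$ be solutions, and fix one of these cutoffs. By \eqref{modeq}, on $B$ we have
\[
\tilde u(x)=\int_BK(x,y)\tilde u(y)\,d\tilde\omega(y)+f(x),\qquad f(x)=a+\int_{X\setminus B}K(x,y)\tilde u(y)\,d\tilde\omega(y),
\]
and similarly for $\tilde v$.

We check the hypotheses of Lemma \ref{key} on $(B,\tilde\omega)$, with $\kappa(A+1)$ in place of $A$. The operator has norm at most $1$ by Lemma \ref{basic} (ii). Condition \eqref{H1} is part of Definition \ref{defcut}. We have $\tilde u\in L^2(B,\tilde\omega)$ because $B$ is away from the pole, and the condition on $f$ is Lemma \ref{tail}. The lower bound on $K$ gives
\begin{equation}\label{avinf}
\av{\tilde u}\le\inf_B\tilde u<\infty .
\end{equation}
Finally, $\av{\tilde u}=0$ would force $\tilde u=0$ on $\{\psi>0\}$, so $\av{\tilde u}>0$. All of this applies to $\tilde v$ as well.

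Apply \eqref{keyest} to the pairs $(\tilde u,\tilde v)$ and $(\tilde v,\tilde u)$. With $\theta=\av{\tilde u}/\av{\tilde v}$ we get
\begin{equation}\label{twosided}
k^{-1}\theta\,v\le u\le k\,\theta\,v\quad\mbox{on }\{\psi=1\},
\end{equation}
where $k$ is the same for all the cutoffs. Choose $x_0$ with $u(x_0),v(x_0)<\infty$. Once $\psi(x_0)=1$, \eqref{twosided} implies $u\le k^2\frac{u(x_0)}{v(x_0)}v$ on $\{\psi=1\}$. These sets increase to $X$, so Lemma \ref{basic} (iii) completes the proof.
\end{proofof}

\begin{proofof}{Theorem \ref{harnack} for $n\le4$.}
Let $X=\Omega=B(0,2)$, and now use $m=\delta$ as the modifier. By \eqref{green}, $d\approx\rho$ is a bounded quasi-metric. Since $n\le4$, we have $d(x,y)\ge c|x-y|^2$ when $|x|\le3/2$. Hence $B=B(0,3/2)$, $R=\sup d$ and $\psi=\min(1,(3-2|x|)_+)$ form a cutoff of order $2$.

By the Riesz decomposition, $u=Tu+h$ in $\Omega$ with $h\ge0$ harmonic. Schur's test gives $\|T\|\le1$. The classical Harnack inequality shows that $f_0=h/\delta$ satisfies the hypothesis of Lemma \ref{tail}. The same holds for $v$. Both functions are bounded on $B$, and $\omega(B)<\infty$. So \eqref{twosided} follows as before, on $B(0,1)$, and \eqref{quot} holds with $C=k^2$.
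\end{proofof}

For the last proof of this section we need the estimates of Frazier, Nazarov and Verbitsky (\cite{FNV}, Theorem 3.1 and Corollary 3.5). If $T$ is an integral operator with a quasi-metric kernel on a $\sigma$-finite measure space and $\|T\|<1$, then at every point
\begin{equation}\label{FNV}
e^{c\,T1}\le\sum_{j=0}^\infty T^j1\le e^{C\,T1},
\end{equation}
where $c,C>0$ depend only on $\kappa$ and $\|T\|$.

\begin{proofof}{Theorem \ref{subcrit}.}
(i) Let $U$ be one of the given shells, with inner radius $r$, and let $G_U$ be its Green's function. By Lemma \ref{cutoffs}, there is a cutoff whose shell $S$ has radii $b^{1/3}r$ and $b^{2/3}r$. It is enough to verify \eqref{H2} for $K$ and $\tilde\omega$, with constants independent of $r$. The proof of Theorem \ref{mainthm} (i) then applies to this sequence of cutoffs.

Suppose $z\ne\infty$, and let $y\in S$. For $x\in\partial U\cap\Omega$ we have $|x-y|\ge cr$. So \eqref{green} and \eqref{rho} give $G(x,y)\le Cr^{-\sigma}\delta(x)\delta(y)$ on $\partial U$. The function $G(\cdot,y)-G_U(\cdot,y)$ is harmonic in $U$, and $\delta$ is comparable to the superharmonic function $\int_\Omega G(\cdot,w)\,dw$. By the maximum principle,
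\[
G(x,y)\le G_U(x,y)+Cr^{-\sigma}\delta(x)\delta(y),\qquad x\in U .
\]
Since $m\approx r^{-\sigma}\delta$ on $S$ and $R\approx r^{-\sigma}$, it follows that
\begin{equation}\label{split}
K(x,y)\le\frac{G_U(x,y)}{m(x)m(y)}+\frac CR,\qquad x,y\in S .
\end{equation}
For $z=\infty$, the maximum principle gives $G\le G_U+Cr^{2-n}$ on $S\times S$, which is again \eqref{split}.

Let $w\ge0$ belong to $L^2(U,\omega)$. By \eqref{form}, the functional $h\mapsto\int hw\,d\omega$ on $C_0^\infty(U)$ has norm at most $\beta\|w\|_{L^2(\omega)}$ with respect to $\|\nabla h\|_{L^2}$. The square of this norm is the Green energy of $w\,d\omega$ (compare \cite{FV1}, Lemma 3.1, and \cite{FV2}, Section 1). Thus
\[
\iint G_U(x,y)w(x)w(y)\,d\omega(x)\,d\omega(y)\le\beta^2\int w^2\,d\omega .
\]
Replacing $w$ by $mw$ and using \eqref{split}, we obtain \eqref{H2} with $\lambda=\beta^2$.

(ii) Use the cutoffs of Lemma \ref{cutoffs} with $b=2$, so that $B=\{x\in\Omega:|x-z|>r\}$. Now \eqref{H2} holds with any $\lambda\in(\|T\|,1)$. In particular, the Picard principle holds.

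Let $T_B$ be the operator with kernel $K$ on $(B,\tilde\omega)$, and let $v_r=\sum_{j\ge0}T_B^j1$. By \eqref{avinf}, $\tilde u$ is bounded below on $B$ by a positive constant, so $\tilde\omega(B)<\infty$. As $\|T_B\|<1$, we get $v_r\in L^2(B,\tilde\omega)$, and $v_r=T_Bv_r+1$. Lemma \ref{key}, applied in both directions, shows that $\tilde u$ is comparable to $\gamma(r)v_r$ for $|x-z|\ge2r$, where $\gamma(r)=\av{\tilde u}/\av{v_r}$. Since $T_B1=\Phi_r$, \eqref{expest} follows from \eqref{FNV}.

If $a>0$, then $aTm\le Tu\le u$. Together with $G(x,y)\ge c\,\delta(x)\delta(y)$, this gives $\int\delta m\,d\omega<\infty$.

Conversely, suppose this integral is finite. Then $Tm\in L^1(\Omega,dx)$. By \eqref{FNV} for the kernel $K$, the function $v=\sum_{j\ge0}T^jm$ satisfies $v\le me^{CTm/m}<\infty$ $dx$-a.e. Also $v=Tv+m$, so $1\le\av{\tilde v}<\infty$. Lemma \ref{key} does not require $v\in L^2$, and with \eqref{avinf} it gives
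\[
\tilde u(x)\le k\,\tilde v(x)\inf_B\tilde u\quad\mbox{for }|x-z|\ge2r .
\]
Letting $r\to0$ and using Lemma \ref{basic} (ii), we find $u\le kav$. Hence $a>0$. Iterating \eqref{inteq} gives $u\ge av$, so $v$ is a solution in the sense of Definition \ref{defsol}. By the Picard principle, $u=av$.
\end{proofof}

\section{Counterexamples in Higher Dimensions}\label{examples}

Let $v>0$ be smooth and superharmonic, and let $q=-\triangle v/v\ge0$. Then $u=vw$ solves $-\triangle u=qu$ if and only if
\begin{equation}\label{weighted}
\mathrm{div}(v^2\nabla w)=0 .
\end{equation}
We take for $v$ the Newtonian potential of a density concentrated along thin tubes going to infinity. Near a line, such a potential behaves like $\mathrm{dist}^{3-n}$, which fails to be square integrable across the line exactly when $n\ge5$. Thin tubes therefore conduct as well as we please, while the region between them conducts poorly. They then play the role of non-parabolic ends of a manifold, and we produce solutions of \eqref{weighted} by the usual minimization of the Dirichlet integral (see, e.g., \cite{Gr}).

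\begin{Lemma}\label{tubes}
Let $n\ge5$. There is a smooth superharmonic function $v>0$ on $\R^n$ with the following properties.

(i) If $D=\R^n$ or $D=\{|x|>1\}$, then \eqref{weighted} has linearly independent solutions $w_1,w_2,\ldots\in C^\infty(\overline D)$ with $0<w_i\le1$ in $D$ and $w_i=0$ on $\partial D$.

(ii) The functions $v$ and $w_i$ are invariant under orthogonal transformations of the last three coordinates.

(iii) If $n\ge6$, then $q=-\triangle v/v$ satisfies \eqref{decay}.
\end{Lemma}

\begin{proof}
\emph{Step 1: the weight.} For large $t$ define
\[
\alpha(t)=\frac{t^{(n-4)/2}}{\log t},\qquad
\Lambda(t)=\begin{cases}(\log t)^4,&n=5,\\8\log\log t,&n\ge6,\end{cases}\qquad
\varepsilon(t)=te^{-\Lambda(t)} .
\]
Fix $t_0\ge3$ such that, for $t\ge t_0$, $\alpha$ is increasing, $\Lambda\ge1$, and
\begin{equation}\label{param}
0\le t\Lambda'\le4\Lambda,\qquad\varepsilon'\le1,\qquad\Lambda e^{(n-5)\Lambda/2}\ge(\log t)^4 .
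\end{equation}
Let $\chi$ be a smooth nonincreasing function equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. For $i\ge1$ let
\[
e_i=(\cos\tfrac1i,\sin\tfrac1i,0,\dots,0),\qquad t_i=2it_0,\qquad\alpha_i(t)=\alpha(t)(1-\chi(t/t_i)),
\]
with $\alpha_i(t)=0$ for $t\le t_i/2$. Each $\alpha_i$ is nondecreasing. Writing $x=te_i+x'$ with $x'\perp e_i$, set
\[
f_i(x)=\alpha_i(t)\,\varepsilon(t)^{1-n}\chi\big(|x'|/\varepsilon(t)\big),\qquad f=\sum_{i\ge1}2^{-i}f_i ,
\]
where $f_i=0$ for $t\le t_i/2$. The sum is locally finite, so $f$ is smooth. The integral of $f_i$ over the hyperplane $x\cdot e_i=t$ is a constant multiple of $\alpha_i(t)$. Hence, for $|x|\ge t_0$,
\begin{equation}\label{far}
\int\frac{f(y)\,dy}{(|x|+|y|)^{n-2}}\le C\int_{t_0}^\infty\frac{\alpha(t)\,dt}{(|x|+t)^{n-2}}\le\frac{C|x|^{1-n/2}}{\log|x|} .
\end{equation}
Let $v$ and $v_i$ be the Newtonian potentials of $f$ and $f_i$. By \eqref{far}, $v$ is finite and smooth, and $-\triangle v=f$.

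Let $x=te_i+x'$ with $t\ge t_0$, and let $r\ge\max(|x'|,\varepsilon(t))$. Consider the part of the support of $f_i$ where $t\le y\cdot e_i\le t+r$. It carries mass at least $c\,r\alpha_i(t)$, and it lies in the closed ball of radius $4r$ about $x$, because $\varepsilon'\le1$. Therefore
\begin{equation}\label{near}
v_i(x)\ge c\,\alpha_i(t)\,r^{3-n},
\end{equation}
with $c$ independent of $i$. Taking $r=\varepsilon(t)$ gives $f_i/v_i\le C\varepsilon(t)^{-2}$ on the support of $f_i$, where $t\le|x|\le2t$. Since $q=f/v\le\sup_if_i/v_i$, this proves (iii).

\emph{Step 2: the tubes can be separated with finite energy.} Let $\mathcal E(w)=\int_{\R^n}v^2|\nabla w|^2\,dx$. Choose a smooth function $g_i:S^{n-1}\to[0,1]$, depending only on the angle to $e_i$, which equals $1$ near $e_i$ and vanishes near the closure of $\{e_j:j\ne i\}$. Put
\[
\varphi_i(x)=\big(1-\chi(|x|/4)\big)\,g_i(x/|x|).
\]
Then $\varphi_i=0$ for $|x|\le2$, and $|\nabla\varphi_i|\le C_i/|x|$. Recall that $\varepsilon(t)/t\to0$. So if $|x|$ is large and $\nabla\varphi_i(x)\ne0$, then $|x-y|\ge c_i(|x|+|y|)$ for every $y$ in the support of $f$. By \eqref{far}, $v(x)\le C_i|x|^{1-n/2}/\log|x|$ at such points. Consequently
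\begin{equation}\label{finite}
\mathcal E(\varphi_i)\le C_i+C_i\int_{t_0}^\infty\frac{dt}{t(\log t)^2}<\infty .
\end{equation}

\emph{Step 3: functions of finite energy have limits along each tube.} Fix $j$. For $t\ge t_j$, $\tau\in(1/2,1)$, and $\theta$ in the unit sphere of $e_j^\perp$, let
\[
r=te^{-\tau\Lambda(t)},\qquad\Gamma(t,\tau,\theta)=te_j+r\theta .
\]
The map $\Gamma$ is injective, with Jacobian $J=r^{n-1}\Lambda(t)$. By \eqref{param},
\[
|\partial_tr|\le1+4\tau\Lambda e^{-\tau\Lambda}\le3,
\]
so $|\partial_t\Gamma|\le4$. Since $\varepsilon(t)\le r\le te^{-\Lambda/2}$ and $n\ge5$, \eqref{near} and \eqref{param} yield
\begin{equation}\label{conduct}
v(\Gamma)^2J\ge c_j\,\alpha(t)^2r^{5-n}\Lambda\ge c_j\,\frac t{(\log t)^2}\,\Lambda e^{(n-5)\Lambda/2}\ge c_j\,t(\log t)^2 .
\end{equation}
Let $M_jw(t)$ denote the mean of $w(\Gamma(t,\tau,\theta))$ over $\tau$ and $\theta$. For Lipschitz $w$ and $t'>t\ge t_j$, the Cauchy--Schwarz inequality and \eqref{conduct} give
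\begin{equation}\label{cauchy}
\begin{aligned}
|M_jw(t')-M_jw(t)|&\le C\int_t^{t'}\!\!\iint|\nabla w(\Gamma)|\,d\tau\,d\theta\,dt''\\
&\le C_j\,\mathcal E(w)^{1/2}\Big(\int_t^\infty\frac{dt''}{t''(\log t'')^2}\Big)^{1/2}=C_j\,\frac{\mathcal E(w)^{1/2}}{(\log t)^{1/2}} .
\end{aligned}
\end{equation}

\emph{Step 4: the solutions.} For $k\ge3$, let $w_{i,k}$ solve \eqref{weighted} in $D\cap B(0,k)$ with boundary values $\varphi_i$, and extend it by $\varphi_i$ to the rest of $\R^n$. Then $w_{i,k}$ is Lipschitz and $0\le w_{i,k}\le1$. By Dirichlet's principle, $\mathcal E(w_{i,k})\le\mathcal E(\varphi_i)$. For large $t'$ we have $M_jw_{i,k}(t')=M_j\varphi_i(t')=\delta_{ij}$, the Kronecker symbol. So \eqref{finite} and \eqref{cauchy} give
\[
|M_jw_{i,k}(t)-\delta_{ij}|\le C_{i,j}(\log t)^{-1/2}\quad\mbox{for }t\ge t_j,
\]
uniformly in $k$. By Schauder estimates, a subsequence of $w_{i,k}$ converges, with all derivatives and locally uniformly on $\overline D$, to a solution $w_i$ of \eqref{weighted} which vanishes on $\partial D$. The last inequality passes to the limit, so $M_jw_i(t)\to\delta_{ij}$ as $t\to\infty$. Hence the $w_i$ are linearly independent. They are positive in $D$ by the strong maximum principle. This proves (i).

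The functions $f$ and $\varphi_i$ have the invariance stated in (ii). So do $v$, the $w_{i,k}$ (by uniqueness for the Dirichlet problem), and the $w_i$.
\end{proof}

\begin{proofof}{Theorems \ref{liouville} (ii), \ref{mainthm} (ii), and \ref{harnack} for $n\ge5$.}
Let $u_i=vw_i$ and $q=-\triangle v/v$, as in Lemma \ref{tubes}. The case $D=\R^n$ gives Theorem \ref{liouville} (ii). If \eqref{quot} held in some dimension $n\ge5$ for all smooth potentials, then by dilation it would hold for $u_1,u_2$ on all balls centered at $0$. This would make $u_1/u_2=w_1/w_2$ bounded, which is impossible since $M_1w_1\to1$ and $M_1w_2\to0$.

For $D=\{|x|>1\}$, the Kelvin transforms $|x|^{2-n}u_i(x/|x|^2)$ solve \eqref{pole} in the punctured unit ball, with potential $|x|^{-4}q(x/|x|^2)$. This proves Theorem \ref{mainthm} (ii) for $z=0$.

Finally, let $n\ge3$, and apply Lemma \ref{tubes} with $D=\R^{n+2}$. For $x\in\R^n$ put $U_i(x)=x_nu_i(x,0,0)$ and $Q(x)=q(x,0,0)$. On radial functions in $\R^3$, the Laplacian acts as $r^{-1}\partial_r^2\,r$. So Lemma \ref{tubes} (ii) implies that $-\triangle U_i=QU_i$ in the half-space $x_n>0$. The $U_i$ are positive and linearly independent there, and they vanish for $x_n=0$. The Kelvin transform centered at $p=(0,\dots,0,-1)$ carries the half-space to a ball, and infinity to its boundary point $p$. The transformed potential is nonnegative and smooth on $\R^n\setminus\{p\}$. A similarity maps this ball to the unit ball and $p$ to $z$.
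\end{proofof}

\begin{Rem}
1. Equation \eqref{weighted} is Laplace's equation for the metric $v^{4/(n-2)}|dx|^2$, whose scalar curvature is nonnegative exactly when $v$ is superharmonic. By Theorem \ref{liouville} (i), a conformal metric on $\R^3$ or $\R^4$ with nonnegative scalar curvature has no nonconstant positive harmonic functions. The weight in Lemma \ref{tubes} satisfies $v(x)\ge c|x|^{1-n/2}/\log|x|$ for large $|x|$, so its metric is complete. Hence, for $n\ge5$, there is a complete conformal metric on $\R^n$ with nonnegative scalar curvature whose bounded harmonic functions form an infinite-dimensional space.

2. Lemma \ref{key} does not use the locality of $\triangle$. The proof of Theorem \ref{liouville} (i) applies equally to the Riesz kernel $|x-y|^{\alpha-n}$, that is, to the integral form of $(-\triangle)^{\alpha/2}u=\omega u$, whenever $0<n-\alpha\le2$.

3. For $n=5$ our example does not satisfy \eqref{decay}, since its tubes shrink faster than any power of $|x|$. We do not know whether \eqref{entire} can have two independent solutions in $\R^5$ when $q\ge0$ is bounded.
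\end{Rem}

\end{document}
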